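\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lemme}[The]{Lemma}
\newtheorem{Prop}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\theoremstyle{remark}
\newtheorem{Rk}[The]{Remark}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Gr}{\mathsf{G}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Cp}{cap}

\title{\large\textbf{NEAR-CRITICAL CLUSTER VOLUMES FOR THE GAUSSIAN FREE FIELD
ON METRIC GRAPHS IN ALL DIMENSIONS}}
\author{Claude}
\date{Autonomous unpublished manuscript}

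\begin{document}
\maketitle

\begin{abstract}
We determine the tail of the volume of a finite level-set cluster of the metric
graph Gaussian free field, uniformly in the volume and in the level near
criticality, up to constants in the prefactor and in the exponent. On $\Z^d$,
$d=3,4,5$, this proves that the lower bound of Drewitz, Pr\'evost and Rodriguez
is sharp, as they conjectured. For $d\geq7$ the tail has an exponential and a
stretched exponential regime, which disproves their mean-field conjecture. For
$d=6$ we find the logarithmic corrections. The orders of all moments of the
volume follow, and with them the susceptibility and gap exponents. The results
hold on graphs with polynomial volume growth and polynomial decay of the Green
function, without any hypothesis on the one-arm probability.
\end{abstract}

\section{Introduction}

Near the critical point of a percolation model, the volume of a finite cluster
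should follow the critical power law up to some scale and decay quickly beyond
it. This cutoff governs the divergence of the moments of the volume, and hence
the susceptibility and gap exponents. We determine it for the level sets of the
Gaussian free field on metric graphs, a model introduced by Lupu \cite{Lup}.

This introduction is restricted to $\Z^d$, $d\geq3$; general graphs appear in
Section~\ref{sec:main}. Let $\phi$ be the free field on the metric graph, let
$\K^a$ be the cluster of the origin in $\{\phi\geq a\}$, and let $|\K^a|$ be its
number of vertices. The critical level is $a=0$, and much is known there. The
probability $\P(|\K^0|\geq n)$ has order $n^{-1/2}$ for $d\geq7$ \cite{CD1}. It
has order $n^{-\frac{d-2}{d+2}}$ for $d\leq5$, by Drewitz, Pr\'evost and
Rodriguez \cite[Theorem~1.1]{DPR} and by Cai and Ding \cite{CD3}. More recent
work treats the scaling limit and the fractal dimension of critical clusters for
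$d\leq5$ \cite{CD4,DPR26}, and the one-arm probability for $d\geq6$
\cite{RSZ,Gao}.

Less is known at levels $a\neq0$. For $d\leq5$ and $|a|\leq1$, Theorem~1.3 and
Proposition~3.4 of \cite{DPR} give
\begin{equation}\label{eq:old}
cn^{-\frac{d-2}{d+2}}\exp\big\{-C|a|^{\frac{d+2}d}n^{\frac{d-2}d}\big\}
\leq\P(n\leq|\K^a|<\infty)\leq\exp\big\{-ca^2n^{\frac{d-2}d}\big\}.
\end{equation}
The two exponents differ by a power of $|a|$. It is conjectured in \cite{DPR}
that the lower bound is the right one, and a different formula is proposed there
for $d\geq7$. Our main result settles both questions and includes $d=6$.

\begin{The}\label{T:Zd}
Let $d\geq3$, and set
\[
S(n)=\begin{cases}
n^{\frac{2(d-2)}{d+2}},&d\leq5,\\
n/\sqrt{\log(en)},&d=6,\\
n,&d\geq7,\end{cases}
\qquad
I(a,n)=\min\Big\{a^2S(n),\ |a|^{\frac{d+2}d}n^{\frac{d-2}d}\Big\}.
\]
There exist $c,C\in(0,\infty)$, depending only on $d$, such that for all
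$a\in[-1,1]$ and $n\geq1$,
\begin{equation}\label{eq:Zd}
cS(n)^{-\frac12}e^{-CI(a,n)}\leq\P(n\leq|\K^a|<\infty)
\leq CS(n)^{-\frac12}e^{-cI(a,n)}.
\end{equation}
\end{The}

For $d\leq5$, $I(a,n)$ differs from $|a|^{\frac{d+2}d}n^{\frac{d-2}d}$ by at most
$1$. Thus \eqref{eq:Zd} matches the lower bound in \eqref{eq:old}, prefactor
included.

For $d\geq7$ the tail is $n^{-1/2}e^{-\Theta(a^2n)}$ as long as
$n\leq|a|^{-(d-2)/2}$, and only then becomes a stretched exponential. The
conjecture in \cite[Remark~5.2,1)]{DPR} is
$n^{-1/2}\exp\{-\Theta((a^2n)^{\frac{d-2}d})\}$. Its lower bound fails: take
$n=xa^{-2}$ with $x$ large and fixed, and let $a\to0$.

For $d=6$ the critical tail is $n^{-1/2}(\log n)^{1/4}$. This agrees with the
results of Gao \cite{Gao}, whose one-arm estimate already yields the upper bound
at $a=0$. To our knowledge, the following are new: the upper bound in
\eqref{eq:Zd} at near-critical levels in every dimension, and the matching lower
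bound for $d\geq6$.

\begin{Cor}\label{C:Zd}
For $k\geq1$ and $0<|a|\leq1$, with constants depending on $d$ and $k$,
\[
\E\big[|\K^a|^k1\{|\K^a|<\infty\}\big]\asymp
\begin{cases}
|a|^{1-k\frac{d+2}{d-2}},&d\leq5,\\
|a|^{1-2k}\log(e/|a|)^{k/2},&d=6,\\
|a|^{1-2k},&d\geq7.\end{cases}
\]
\end{Cor}

The susceptibility exponent is therefore $\frac4{d-2}\vee1$ and the gap exponent
is $\frac{d+2}{d-2}\vee2$, on both sides of the critical point. For $d\leq5$ these
are the values predicted in \cite[Table~1]{DPR23}. The lower bounds for $d\neq6$
are in \cite{DPR}. The upper bound for $k=1$ was known for $d=3$ \cite{DPR23},
and up to logarithms for $d=4$ \cite{DPRarm}.

\bigskip
We now describe the proof. Changing the level from $0$ to $a$ weights a finite
cluster $K$ by $e^{-a^2\Cp(K)/2}$, so the problem is to find the joint law of
the volume and the capacity at criticality. A typical cluster of volume $n$ has
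capacity $S(n)$, which accounts for the first term in $I(a,n)$. The cluster can
also compress itself. We show that a capacity $s\ll S(n)$ costs
$\exp\{-\Theta(n^2s^{-\frac{d+2}{d-2}})\}$, and optimising over $s$ gives the
second term.

For the upper bound we explore the cluster continuously, following Lupu and
Werner \cite{LW} and Ding and Wirth \cite{DW}. Every test function yields an
exponential martingale, but the one that detects the volume depends on the shape
of the cluster. We therefore average the martingales over a Gaussian test
function, and shift that function once the cluster is known. This device is the
method of mixtures, in its PAC-Bayesian form \cite{PKL,Cat}. Its price is a sum
over scales of capacities of the cluster for massive walks, which a second
martingale bounds by the volume. A similar sum of local capacities appears, in
expectation, as an entropy cost in Gao's work on $\Z^6$ \cite{Gao}. We need no
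one-arm estimate and no isomorphism theorem. For the lower bound we grow a
slightly supercritical cluster in stages, each time moving to a ball in which it
is concentrated. The upper bound shows that this procedure is unlikely to get
stuck.

Section~\ref{sec:main} states the results on general graphs, and
Section~\ref{sec:prep} sets up the exploration. Section~\ref{sec:ub} contains the
upper bounds, Section~\ref{sec:lb} constructs compressed clusters, and
Section~\ref{sec:end} concludes. Constants $c,C,\dots$ are positive and finite,
depend only on the parameters in the assumptions below, and may change between
occurrences. Constants with a subscript are fixed.

\section{Setup and main results}\label{sec:main}

We use the framework of \cite[Section~2]{DPR}. Let $\G=(G,\lambda)$ be a
connected, locally finite weighted graph with a metric $d$ and an origin $0$, and
put $\lambda_x=\sum_y\lambda_{x,y}$. The random walk $X$ has generator
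$\Delta f(x)=\lambda_x^{-1}\sum_y\lambda_{x,y}(f(y)-f(x))$, laws $P_x$, and Green
function $g(x,y)=\lambda_y^{-1}\int_0^\infty P_x(X_v=y)\,dv$. Throughout we assume
that, for some $0<\nu\leq\alpha-2$,
\begin{align}
&\lambda_{x,y}\geq c\lambda_x\quad\text{for }x\sim y,\tag{$p_0$}\\
&cr^\alpha\leq\lambda(B(x,r))\leq Cr^\alpha\quad\text{for }x\in G,\ r\geq1,
\tag{$V_\alpha$}\\
&c\leq g(x,x)\leq C,\qquad cd(x,y)^{-\nu}\leq g(x,y)\leq Cd(x,y)^{-\nu}
\quad\text{for }x\neq y.\tag{$G_\nu$}
\end{align}
The metric graph replaces each edge by a cable of length $1/(2\lambda_{x,y})$,
and $\phi$ is the Gaussian free field on it. We keep the notation $\K^a$ and
$|\K^a|$, and write $\K=\K^0$. Under these assumptions
$c\leq\lambda_{x,y}\leq\lambda_x\leq C$ for $x\sim y$, $\Cp(B(x,r))\leq Cr^\nu$
for $r\geq1$, and $\K$ is a.s.\ bounded; see \cite[Sections~2 and~3]{DPR} and
\cite{DPR22}.

Let $\beta=\alpha-\nu$ and $\delta=(2\alpha-\nu)/\nu$. For $r,s\geq1$ define
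\[
w(r)=\begin{cases}
r^{\beta-\nu/2},&2\alpha>3\nu,\\
\sqrt{\log(er)},&2\alpha=3\nu,\\
1,&2\alpha<3\nu,\end{cases}
\qquad V(s)=s\,w(s^{1/\nu}),\qquad S=V^{-1},
\]
and $I(a,n)=\min\{a^2S(n),(|a|^\delta n)^{\nu/\alpha}\}$. In all three cases, for
$r,s,t,n\geq1$,
\begin{equation}\label{eq:V}
\begin{gathered}
w(r)\geq r^{\beta-\nu/2},\qquad V(s)\geq s^{\delta/2},\qquad
tV(s)\leq V(ts)\leq t^CV(s),\\
\int_0^nS(v\vee1)^{-\frac12}dv\leq CnS(n)^{-\frac12}.
\end{gathered}
\end{equation}

\begin{The}\label{T:main}
For all $a\in[-1,1]$ and $n\geq1$,
\[
cS(n)^{-\frac12}e^{-CI(a,n)}\leq\P(n\leq|\K^a|<\infty)
\leq CS(n)^{-\frac12}e^{-cI(a,n)}.
\]
\end{The}

For $2\alpha>3\nu$, the lower bound is that of \cite[Theorem~2.2]{DPR}. It is
proved there under the hypothesis that the one-arm probability at distance $r$ is
$O(r^{-\nu/2})$, which we do not need.

\begin{Cor}\label{C:main}
For $k\geq1$ and $0<|a|\leq1$, with constants also depending on $k$,
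\[
\E\big[|\K^a|^k1\{|\K^a|<\infty\}\big]\asymp|a|\,V(a^{-2})^k.
\]
\end{Cor}

Taking $\alpha=d=\nu+2$ gives Theorem~\ref{T:Zd} and Corollary~\ref{C:Zd}, since
the two definitions of $S$ agree up to constants. Both results rest on the
following Gaussian tail for the volume of a critical cluster of bounded capacity.

\begin{The}\label{T:joint}
There exist $c,C$ such that for all $s\geq1$ and $n\geq CV(s)$,
\[
\P(|\K|\geq n,\ \Cp(\K)\leq s)\leq Cs^{-\frac12}\exp\{-cn^2s^{-\delta}\}.
\]
If moreover $n\leq cs^{\alpha/\nu}$, this probability is at least
$cs^{-\frac12}\exp\{-Cn^2s^{-\delta}\}$.
\end{The}

The last restriction is necessary, because $|\K|\leq C\Cp(\K)^{\alpha/\nu}$ by
\eqref{eq:FK} below.

\section{Some preparation}\label{sec:prep}

\subsection{Green function estimates}
Inner products and norms on $G$ refer to the measure $\lambda$. Let
$\En(f)=\langle f,-\Delta f\rangle$ be the Dirichlet form and $\Gr$ the operator
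with kernel $g$. For $r\geq1$ let $\Gr_r=(r^{-\beta}-\Delta)^{-1}$, with kernel
$g_r$, and $\En_r(f)=\En(f)+r^{-\beta}\|f\|_2^2$. For finite $U\subset G$,
\cite[Lemma~3.2]{DPR} and its proof give
\begin{equation}\label{eq:FK}
\|\Gr1_U\|_\infty\leq C|U|^{\beta/\alpha},\qquad \Cp(U)\geq c|U|^{\nu/\alpha}.
\end{equation}
The first bound implies the Faber--Krahn inequality
$\|f\|_2^2\leq C|\mathrm{supp}\,f|^{\beta/\alpha}\En(f)$. By Nash's method (see
\cite{Cou,GT}), this yields
\begin{equation}\label{eq:heat}
\|e^{v\Delta}\|_{1\to\infty}\leq Cv^{-\alpha/\beta},\qquad v>0.
\end{equation}
Hence $g_r(x,y)\geq e^{-vr^{-\beta}}(g(x,y)-Cv^{-\nu/\beta})$ for all $v>0$.
Taking for $v$ a large multiple of $r^\beta$, we get
\begin{equation}\label{eq:gr}
g_r(x,y)\geq cr^{-\nu}\quad\text{if }d(x,y)\leq2r.
\end{equation}

\subsection{Capacity of a potential}
A \emph{potential} is a finitely supported function $W:G\to[0,\infty]$. Kill $X$
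at rate $W(x)/\lambda_x$ while it is at $x$, and instantly if $W(x)=\infty$. Let
$\zeta$ be the killing time, $X_\zeta$ the place of killing, $\Gr_W$ the Green
operator of the killed walk, and $p_W=P_\cdot(\zeta<\infty)$. With vectors and
matrices indexed by the support of $W$, define for arbitrary $h,h':G\to\R$
\[
Q_W(h,h')=h^{T}(g+W^{-1})^{-1}h',\qquad Q_W(h)=Q_W(h,h),
\]
and set $e_W=(g+W^{-1})^{-1}1$ and $\Cp(W)=Q_W(1)$. The resolvent identity and
completion of squares give the standard formulas
\begin{gather}
Q_W(h)=\inf_f\Big\{\En(f)+\sum_xW(x)(f-h)^2(x)\Big\}
=\sup_\mu\big\{2\mu^Th-\mu^T(g+W^{-1})\mu\big\},\label{eq:var}\\
Q_W(\Gr f)=\langle f,(\Gr-\Gr_W)f\rangle,\qquad
p_W=\sum_yg(\cdot,y)e_W(y).\label{eq:res}
\end{gather}
The infimum is over the $\En$-closure of the finitely supported functions, and is
attained at $x\mapsto E_x[h(X_\zeta);\zeta<\infty]$. The number $e_W(y)$ equals
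$W(y)(1-p_W(y))$ if $W(y)<\infty$, and $\sum_z\lambda_{y,z}(1-p_W(z))$ otherwise.
It is therefore nonnegative, and it decreases when $W$ is increased at other
sites. The functional $\Cp$ is increasing and subadditive, and
$\Cp(\infty1_U)=\Cp(U)$.

Replacing $(\En,g)$ by $(\En_r,g_r)$ defines $\Cp_r(W)$, with minimiser
$p_{W,r}=E_\cdot[e^{-r^{-\beta}\zeta}]$. It has the same properties, and
$\Cp\leq\Cp_{2r}\leq\Cp_r$. For a vertex $y$ with $W(y)<\infty$, put
\[
\sigma(h)=h(y)-E_y[h(X_\zeta);\zeta<\infty],\qquad\sigma_r=1-p_{W,r}(y).
\]
Differentiating the infimum in \eqref{eq:var} gives
\begin{equation}\label{eq:der}
\frac{\partial Q_W(h,h')}{\partial W(y)}=\sigma(h)\sigma(h'),\qquad
\frac{\partial\Cp_r(W)}{\partial W(y)}=\sigma_r^2.
\end{equation}

\begin{Lemme}\label{L:pot}
Let $W$ be a potential, $q=\Cp(W)$ and $r\geq1$.

\noindent\textup{(a)} If $\|f\|_\infty\leq1$, then
$|\sigma(r^{-\beta}\Gr_rf)|\leq4\sigma_r$.

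\noindent\textup{(b)} If $\|f\|_1<\infty$, then
$Q_W(\Gr f)\leq\|\Gr|f|\|_\infty^2\,q$.

\noindent\textup{(c)} The function $\eta_W=(2p_W-1)_+$ equals $1$ on
$\{W=\infty\}$, and
\[
\En(\eta_W)\leq4q,\qquad|\mathrm{supp}\,\eta_W|\leq Cq^{\alpha/\nu},\qquad
\|\Gr\eta_W\|_\infty\leq Cq^{\beta/\nu}.
\]
Moreover, $\Cp_r(W)\leq C(q+r^{-\beta}q^{\alpha/\nu})$.
\end{Lemme}

\begin{proof}
(a) The function $h=r^{-\beta}\Gr_rf$ satisfies $\|h\|_\infty\leq1$ and
$\|\Delta h\|_\infty\leq2r^{-\beta}$. Let $T$ be an independent exponential time
of mean $r^\beta$, so that $P_y(T<\zeta)=\sigma_r$ and
$E_y[\zeta\wedge T]=r^\beta\sigma_r$. By Dynkin's formula,
$|h(y)-E_y[h(X_{\zeta\wedge T})]|\leq2\sigma_r$. Replacing $h(X_{\zeta\wedge T})$
by $h(X_\zeta)1\{\zeta<\infty\}$ costs at most $2P_y(T<\zeta)$.

(b) The kernel of $\Gr-\Gr_W$ is nonnegative, so by \eqref{eq:res} we may assume
$f\geq0$. Then
$(\Gr-\Gr_W)f=E_\cdot[\Gr f(X_\zeta);\zeta<\infty]\leq\|\Gr f\|_\infty p_W$, and
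$\langle f,p_W\rangle=\sum_ye_W(y)\Gr f(y)\leq\|\Gr f\|_\infty q$.

(c) Since $1-\eta_W\leq2(1-p_W)$, we have
$\En(\eta_W)+\sum W(1-\eta_W)^2\leq4q$. The support of $\eta_W$ is the finite set
$\{p_W>\frac12\}$, whose capacity is at most $\En(2p_W\wedge1)\leq4q$. Now apply
\eqref{eq:FK}. For the last claim, use $\eta_W$ as a test function.
\end{proof}

\subsection{The exploration}
From now on all events are intersected with $\{\phi_0>0\}$. We grow a set of
vertices $A_t$, starting from $A_0=\{0\}$. A cable is \emph{available} if it joins
$A_t$ to a vertex $y\notin A_t$ and no zero of $\phi$ has been found on it. We
reveal $\phi$ at unit speed along an available cable, moving towards $y$. We stop
at the first zero, and add $y$ to $A_t$ if it is reached. Cables may be chosen by
any adapted rule, and a cable may be paused at a stopping time and resumed later.
Let $(\F_t)$ be the filtration of the exploration.

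Define a potential by $W_t=\infty$ on $A_t$ and
\[
W_t(y)=\sum_{x\in A_t,\,x\sim y}\Big(\frac1{2l_{x,y}}-\lambda_{x,y}\Big),
\qquad y\notin A_t,
\]
where $l_{x,y}$ is the length of the unrevealed part of the cable. The summand is
the conductance gained by shortening that cable. By the strong Markov property,
given $\F_t$ the field on $G$ is Gaussian with covariance $\Gr_{W_t}$. Its mean
$H_t\geq0$ is the harmonic extension of the revealed values. Thus the $H_t(x)$
are continuous martingales, with brackets given by the kernel of
$\Gr_{W_0}-\Gr_{W_t}$; see \cite{LW,DW}. The function $\Delta H_t$ vanishes
wherever $W_t$ does. For any $h:G\to\R$, set
\[
M_t(h)=\langle h,-\Delta H_t\rangle,\qquad M_t=M_t(1),\qquad Q_t=Q_{W_t},\qquad
J_t=\Cp(W_t).
\]
These quantities involve only finitely many values of $h$. By \eqref{eq:res},
\eqref{eq:der} and localisation, $M_t(h)$ is a continuous local martingale with
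\begin{equation}\label{eq:bracket}
d\langle M(h),M(h')\rangle_t=dQ_t(h,h')=\sigma(h)\sigma(h')\,dW_t .
\end{equation}
Here $\sigma$ and $dW_t$ are evaluated at the current target $y$. Initially,
$M_0(h)=h(0)\phi_0/g(0,0)$ and $Q_0(h)=h(0)^2/g(0,0)$. When no cable is available
any more, $A_\infty=\K\cap G$, $H_\infty=\phi1_{A_\infty}$, $J_\infty=\Cp(\K)$ and
$M_\infty=0$. We shall compare $|\K|$ with the \emph{mass} $N=N_\infty$, where
\[
N_t=\sum_{x\in A_t}\lambda_x\phi_x .
\]

Let $\P_b$ be the law of $\phi+b$. As long as $J_t$ is bounded, the explored set
stays in a deterministic finite region, by \eqref{eq:FK}. The Cameron--Martin
formula, applied to a shift equal to $b$ on that region, gives
\begin{equation}\label{eq:CM}
\frac{d\P_b}{d\P}\Big|_{\F_\tau}=\exp\big\{bM_\tau-\tfrac12b^2J_\tau\big\}
\quad\text{for stopping times $\tau$ with $J_\tau$ bounded.}
\end{equation}
Under $\P_b$, therefore, $M_t(h)-bQ_t(1,h)$ is a local martingale with the same
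bracket. Since $M_\infty=0$, we also recover the following identity
(cf.~\cite{DPR23}):
\begin{equation}\label{eq:tilt}
\P(n\leq|\K^a|<\infty)=\E\big[e^{-a^2J_\infty/2};\,|\K|\geq n\big],
\qquad a\in\R,\ n\geq1.
\end{equation}
In the same way, $\P_{-b}(N\geq n)=\E[e^{-b^2J_\infty/2};N\geq n]$ for $b\geq0$.

Finally, $M_t\geq0$, because $M_t$ is the integral of $H_t$ against the
equilibrium measure of the support of $W_t$. So $M_t=Y_{J_t-J_0}$, where $Y$ is a
Brownian motion started from $M_0$, and $J_\infty-J_0$ is the first zero of $Y$.
Under $\P_b$ the process $Y$ has drift $b$. Hence, as in \cite{DW,DPR22}, for
$s\geq1$ and $b\in[0,1]$,
\begin{equation}\label{eq:captail}
\P(J_\infty\geq s)\asymp s^{-\frac12},\qquad
\P_b(J_\infty\geq s)\leq C(b+s^{-\frac12}).
\end{equation}

\section{Volume at given capacity}\label{sec:ub}

The goal of this section is Corollary~\ref{C:ub}, which contains the upper bounds
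in Theorems~\ref{T:main} and~\ref{T:joint}. We first bound the capacities
$\Cp_r(W_\infty)$ by the mass.

Fix $r\geq1$. Using a maximal $r$-separated set $\{z_i\}$, partition $G$ into
cells $B_i$ with $B(z_i,r/3)\subset B_i\subset B(z_i,r)$. Put
$h_i=r^{-\beta}\Gr_r1_{B_i}$, so that $\sum_ih_i=1$.

\begin{Lemme}\label{L:cells}
For a potential $W$, the numbers $q_i=\Cp(W1_{B_i})$ satisfy $q_i\leq Cr^\nu$ and
\[
q_i\leq CQ_W(h_i),\qquad \Cp_r(W)\leq C\sum_iq_i,\qquad
\sum_iq_i^2\leq Cr^\nu\big(\Cp_r(W)-\Cp_{2r}(W)\big).
\]
\end{Lemme}

\begin{proof}
First, $q_i\leq\Cp(B_i)\leq Cr^\nu$. By \eqref{eq:gr}, $h_i\geq c'$ on $B_i$. If
$f$ is a test function for $Q_W(h_i)$ in \eqref{eq:var}, then using
$(f_+/c')\wedge1$ for $\Cp(W1_{B_i})$ gives $q_i\leq CQ_W(h_i)$. Next,
Lemma~\ref{L:pot}(c) and $q_i\leq Cr^\nu$ give $\Cp_r(W1_{B_i})\leq Cq_i$, and
$\Cp_r$ is subadditive.

For the last bound, \eqref{eq:gr} and the massive version of \eqref{eq:res} give
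$p_{W,r}\geq p_{W1_{B_i},r}\geq cr^{-\nu}q_i$ on $B_i$. Using $p_{W,r}$ as a test
function for $\Cp_{2r}(W)$, we obtain
\[
\Cp_r(W)-\Cp_{2r}(W)\geq(1-2^{-\beta})r^{-\beta}\|p_{W,r}\|_2^2
\geq cr^{-\nu}\sum_iq_i^2.\qedhere
\]
\end{proof}

\begin{Prop}\label{P:capr}
For all $r\in\{1,2,4,\dots\}$ and $L\geq1$,
\[
\P\Big(\Cp_r(W_\infty)>C\Big(\frac N{w(r)}+r^\nu L\Big)\Big)
\leq Cr^{-\frac\nu2}e^{-L}.
\]
\end{Prop}

\begin{proof}
Write $\Cp_r$ for $\Cp_r(W_\infty)$, and define $q_i$ from $W_\infty$. We first
show that for each $\gamma>0$, outside an event of probability
$Cr^{-\nu/2}e^{-L}$,
\begin{equation}\label{eq:onescale}
\Cp_r\leq C\Big(\sqrt\gamma\,r^{-\beta}N+\gamma L+r^\nu
+\sum_iq_i1\{q_i>\gamma\}\Big).
\end{equation}
Let $\tau=\inf\{t:J_t\geq r^\nu\}$. If $\tau=\infty$, then \eqref{eq:onescale}
holds by Lemma~\ref{L:pot}(c). Since $\P(\tau<\infty)\leq Cr^{-\nu/2}$, it suffices
to show that on $\{\tau<\infty\}$, given $\F_\tau$, it fails with probability at
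most $e^{-L}$.

Write $M^i_t=M_t(h_i)$ and $Q^i_t=Q_t(h_i)$. Lemma~\ref{L:pot}(a), applied to
$f=\sum_i\pm1_{B_i}$, gives $\sum_i|\sigma(h_i)|\leq4\sigma_r$. Also
$\sum_i|\Delta h_i|\leq2r^{-\beta}$. Together with \eqref{eq:der} and
Lemma~\ref{L:pot}(c), these bounds yield
\begin{equation}\label{eq:sums}
\sum_iQ^i_\tau\leq C+16\Cp_r(W_\tau)\leq Cr^\nu,\qquad
\sum_i|M^i_\infty|\leq2r^{-\beta}N.
\end{equation}
The function $F(x)=\sqrt{1+x^2}-1$ satisfies $0\leq F(x)\leq|x|$, $|F'|\leq1$,
$F''\geq0$ and $F+\frac12F''\geq\frac13$. Let
\[
\Phi^i_t=\big(\gamma+Q^i_t\wedge\gamma\big)F\big(M^i_t/\sqrt\gamma\big).
\]
By It\^o's formula,
$d\Phi^i_t\geq\frac13\,d(Q^i_t\wedge\gamma)+\theta^i_t\,dM^i_t$, with
$|\theta^i_t|\leq2\sqrt\gamma$. For a finite set of indices, let
$\mathcal M=\sum_i\int_\tau^\infty\theta^i_t\,dM^i_t$. By \eqref{eq:bracket} and
\eqref{eq:der}, its bracket is at most
$64\gamma\int\sigma_r^2\,dW_t\leq64\gamma\Cp_r$. The exponential supermartingale
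inequality then gives, for $\eps>0$,
\[
-\mathcal M\leq\eps\Cp_r+32\gamma L/\eps
\]
with conditional probability at least $1-e^{-L}$. We have $\Phi^i_\tau\geq0$ and
$\Phi^i_\infty\leq2\sqrt\gamma|M^i_\infty|$. So on this event \eqref{eq:sums}
gives
\[
\sum_iQ^i_\infty\wedge\gamma\leq
C\big(\sqrt\gamma\,r^{-\beta}N+r^\nu+\gamma L/\eps\big)+3\eps\Cp_r .
\]
The right side does not depend on the index set. By monotone convergence, the
bound holds for the full sum with the same probability. By Lemma~\ref{L:cells},
\[
\Cp_r\leq C\sum_iQ^i_\infty\wedge\gamma+C\sum_iq_i1\{q_i>\gamma\}.
\]
Choosing $\eps$ small proves \eqref{eq:onescale}.

We now distinguish three cases. Taking $\gamma=Cr^\nu$ removes the last sum in
\eqref{eq:onescale}. This proves the proposition if $2\alpha>3\nu$, and also for
$r=1$ in all cases. If $2\alpha<3\nu$, use $\Cp_r\leq\Cp_1$ and the case $r=1$
with $L+\nu\log r$ in place of $L$.

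Suppose finally that $2\alpha=3\nu$, that is, $\beta=\nu/2$. Let $r=2^k$ with
$k\geq1$, and put $u_j=\Cp_{2^j}$. For $0\leq j<k$, apply \eqref{eq:onescale} at
scale $2^j$, with $\gamma=C'2^{j\nu}/(j+1)$ and with $L_j=L+\nu(k-j)$ in place of
$L$. The exceptional probabilities add up to at most $Cr^{-\nu/2}e^{-L}$. Bound
the last sum in \eqref{eq:onescale} by $\gamma^{-1}\sum_iq_i^2$, and use
Lemma~\ref{L:cells}. If $C'$ is large enough, we get
\[
u_j\leq C\big(N(j+1)^{-\frac12}+2^{j\nu}L_j\big)+(j+1)(u_j-u_{j+1}).
\]
Equivalently, $(j+1)u_{j+1}-ju_j\leq C(N(j+1)^{-1/2}+2^{j\nu}L_j)$. Summing over
$j<k$ gives $ku_k\leq C(N\sqrt k+r^\nu L)$, which implies the claim.
\end{proof}

The next proposition is the central estimate.

\begin{Prop}\label{P:key}
For all $s,L\geq1$,
\begin{gather}
\P\big(J_\infty\leq s,\ N>C(|\K|+s^{\beta/\nu}L)\big)\leq Ce^{-L},
\label{eq:masscount}\\
\P\big(\tfrac s2\leq J_\infty\vee1\leq s,\
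N+|\K|>C(V(s)+s^{\delta/2}\sqrt L)\big)\leq Cs^{-\frac12}e^{-L}.\label{eq:key}
\end{gather}
\end{Prop}

\begin{proof}
Let $R$ be the smallest power of $2$ with $R\geq C_0s^{1/\nu}$. By
Lemma~\ref{L:pot}(c), we can fix $C_0\geq1$ so that
$\|\Gr\eta_{W_\infty}\|_\infty\leq R^\beta/2$ on $\{J_\infty\leq s\}$. Below, $r$
ranges over the powers of $2$ in $[1,R]$. By Proposition~\ref{P:capr}, outside an
event of probability $Cs^{-1/2}e^{-L}$,
\begin{equation}\label{eq:allscales}
\Cp_r(W_\infty)\leq C\big(N/w(r)+r^\nu(L+\log(R/r))\big)\quad\text{for all }r.
\end{equation}
The same holds for the bound $\phi_0\leq C\sqrt{L+\log s}$. We discard both
exceptional events.

\medskip\noindent\emph{Step 1: a Gaussian test function.}
For $m\in\{0,1\}$, let $\pi_m$ be the law of the centred Gaussian field $h$ on $G$
with covariance operator $R^{-(m+1)\beta}\Gr_R^{m+2}$. Put $Q'=Q_\infty-Q_0$ and
$T_m=\int Q'(h)\,\pi_m(dh)$. We claim that
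\begin{equation}\label{eq:T}
T_0\leq C(R^{-\beta}N+L),\qquad T_1\leq C(R^{-2\beta}w(R)N+L).
\end{equation}
At a given time, write $\sigma(h)=\langle h,\mu\rangle$ with $\mu$ finitely
supported, and let $\mu_r=r^{-\beta}\Gr_r\mu$. By duality, Lemma~\ref{L:pot}(a)
says that $\|\mu_r\|_1\leq4\sigma_r$. For $v=r^\beta$ we have
$\mu=(1-v\Delta)\mu_r$. The bound $(1+x)^2e^{-x}\leq Ce^{-x/2}$ for $x\geq0$ and
\eqref{eq:heat} then give
\[
\langle\mu,e^{v\Delta}\mu\rangle\leq C\langle\mu_r,e^{v\Delta/2}\mu_r\rangle
\leq Cr^{-\alpha}\sigma_r^2 .
\]
The left side decreases in $v$. Since $\Delta$ is bounded, its values for
$v\in[0,1]$ are comparable. Inserting this in
$\Gr_R^{m+2}=\int_0^\infty\frac{v^{m+1}}{(m+1)!}e^{-vR^{-\beta}}e^{v\Delta}dv$, we
obtain
\[
\langle\mu,\Gr_R^{m+2}\mu\rangle\leq C\sum_rr^{(m+2)\beta-\alpha}\sigma_r^2 .
\]
Integrating along the exploration with \eqref{eq:der} gives
\[
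T_m\leq CR^{-(m+1)\beta}\sum_rr^{(m+1)\beta-\nu}\Cp_r(W_\infty).
\]
Now \eqref{eq:T} follows from \eqref{eq:allscales}, because
$\sum_rr^{\beta-\nu}/w(r)\leq C$ and $\sum_rr^{2\beta-\nu}/w(r)\leq Cw(R)$.

\medskip\noindent\emph{Step 2: shifting the test function.}
Suppose that, under some probability measure, $\ell(h)$ is for each $h$ the
terminal value of a continuous local martingale started at $0$ with total bracket
$Q'(h)$. Suppose also that $\ell(h)$ is pathwise a linear function of finitely
many values of $h$. Then
\[
\mathcal Z=\int\exp\big\{\ell(h)-\tfrac12Q'(h)\big\}\,\pi_m(dh)
\]
has mean at most $1$. Fix a realisation of the exploration and a finitely
supported $\eta$, which may depend on this realisation. The function
$h_*=\Gr_R\eta$ has squared Cameron--Martin norm $\|h_*\|_*^2=R^\beta\|\eta\|_2^2$
if $m=0$, and $\|h_*\|_*^2=R^{2\beta}\En_R(\eta)$ if $m=1$. Shift $h$ by $xh_*$,
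where $x>0$, and apply Jensen's inequality:
\[
\log\mathcal Z\geq x\ell(h_*)-\tfrac{x^2}2\big(Q'(h_*)+\|h_*\|_*^2\big)
-\tfrac12T_m .
\]
Optimising over $x$, we find that on $\{\mathcal Z\leq e^{2L}\}$, for all such
$\eta$ simultaneously,
\begin{equation}\label{eq:PAC}
\ell(h_*)\leq\big(Q'(h_*)+\|h_*\|_*^2\big)^{\frac12}(4L+T_m)^{\frac12}.
\end{equation}
We use this on $\{J_\infty\leq s\}$, with $1_{A_\infty}\leq\eta\leq\eta_{W_\infty}$.
Then $-\Delta h_*=\eta-R^{-\beta}h_*$ and $0\leq h_*\leq R^\beta/2$. Hence
$-\Delta h_*\geq\frac12$ on $A_\infty$, and
\begin{equation}\label{eq:detect}
M_\infty(h_*)\geq N/2,\qquad M_0(h_*)\leq CR^\beta\sqrt{L+\log s}.
\end{equation}

\medskip\noindent\emph{Step 3: proof of \eqref{eq:masscount}.}
Take $m=0$, $\ell=M_\infty-M_0$ and $\eta=1_{A_\infty}$. Then
$Q'(h_*)\leq\En(h_*)\leq\langle\eta,h_*\rangle\leq CR^\beta|\K|$ and
$\|h_*\|_*^2\leq CR^\beta|\K|$. No prefactor is needed here, so we may use
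$\phi_0\leq L$, which fails with probability at most $Ce^{-L}$. This gives
$M_0(h_*)\leq CR^\beta L$. By \eqref{eq:T}, \eqref{eq:PAC} and \eqref{eq:detect},
outside an event of probability $Ce^{-L}$,
\[
N\leq CR^\beta L+C|\K|^{\frac12}(N+R^\beta L)^{\frac12}.
\]
This implies \eqref{eq:masscount}.

\medskip\noindent\emph{Step 4: proof of \eqref{eq:key}.}
Take $m=1$ and $\eta=\eta_{W_\infty}$. We have
$\Gr|\Delta h_*|\leq\Gr\eta+R^{-\beta}\Gr\Gr_R\eta\leq2\Gr\eta$. So
Lemma~\ref{L:pot}(b),(c) give, on $\{J_\infty\leq s\}$,
\begin{equation}\label{eq:Qh}
Q_t(h_*)\leq CR^{2\beta}J_t\quad\text{for all }t,\qquad
\|h_*\|_*^2\leq CR^{2\beta}s.
\end{equation}
To keep the factor $s^{-1/2}$, we condition the exploration to survive. Assume
$s\geq4(J_0\vee1)$; for smaller $s$, take $\P^*=\P$ and $D=0$ in what follows. Let
$\tau=\inf\{t:J_t-J_0\geq s/4\}$, which is finite on the event in \eqref{eq:key}.
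Let $\P^*$ have density $M_\tau/M_0$ with respect to $\P(\cdot\,|\F_0)$. Under
$\P^*$, the process $Y$ is a three-dimensional Bessel process on $[0,s/4]$. By
Girsanov's theorem, Step~2 applies under $\P^*$ to
\[
\ell(h)=M_\infty(h)-M_0(h)-D(h),\qquad D(h)=\int_0^\tau\frac{dQ_t(1,h)}{M_t}.
\]

To bound $D(h_*)$, cut $[0,s/4]$ at the points $1,2,4,\dots$. Let $[v_j,v_{j+1}]$,
$j\geq0$, be the resulting intervals, and put
$\Xi_j=\int_{v_j}^{v_{j+1}}Y_v^{-2}dv$. Let $\Xi$ be the average of the $\Xi_j$
with weights proportional to $2^{j/2}$. The Kunita--Watanabe inequality,
\eqref{eq:Qh} and concavity give
\[
|D(h_*)|\leq CR^\beta\sum_j2^{j/2}\Xi_j^{1/2}\leq CR^\beta\sqrt{s\,\Xi}.
\]
Under $\P^*$, the process $Y_v^{-1/2}\exp\{\frac18\int_0^vY^{-2}\}$ is a positive
local martingale. By Cauchy--Schwarz,
\[
\E^*\big[e^{\Xi_j/16}\big]\leq
\big(\E^*[Y_{v_j}^{-1/2}]\,\E^*[Y_{v_{j+1}}^{1/2}]\big)^{\frac12}
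\leq C(1+M_0^{-1}).
\]
Here we used $\E^*[Y_v^{-1/2}]\leq C(M_0^{-1/2}\wedge v^{-1/4})$ and
$\E^*[Y_v^{1/2}]\leq C(M_0^{1/2}+v^{1/4})$. By convexity, the same bound holds for
$\Xi$. So the event
$E=\{\tau<\infty\}\cap(\{\mathcal Z>e^{2L}\}\cup\{\Xi>32L\})$ satisfies
$\P^*(E)\leq C(1+M_0^{-1})e^{-2L}$. Since $\E^*[Y_v^{-2}]\leq1/v$,
\[
\P(E\,|\F_0)=\E^*\big[M_0/Y_{s/4};E\big]\leq CM_0s^{-\frac12}\P^*(E)^{\frac12}
\leq C(1+M_0)s^{-\frac12}e^{-L}.
\]
Thus $\P(E)\leq Cs^{-1/2}e^{-L}$. Off $E$, the bounds
\eqref{eq:T}--\eqref{eq:Qh} give
\[
N\leq CR^\beta\sqrt{sL}+C\sqrt{s\,w(R)N}.
\]
As $R^\beta\sqrt s\asymp s^{\delta/2}$, we conclude that
$N\leq C(V(s)+s^{\delta/2}\sqrt L)$.

It remains to bound $|\K|$. By \eqref{eq:allscales} with $r=1$,
\[
|\K|\leq C\|p_{W_\infty,1}\|_2^2\leq C\Cp_1(W_\infty)\leq C(N+L+\log R).
\]
Also $|\K|\leq Cs^{\alpha/\nu}$ by \eqref{eq:FK}. Since
$L\wedge s^{\alpha/\nu}\leq s^{\delta/2}\sqrt L$ and $\log R\leq CV(s)$, this
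proves \eqref{eq:key}.
\end{proof}

\begin{Cor}\label{C:ub}
For $s\geq1$ and $n\geq CV(s)$,
\begin{equation}\label{eq:ub1}
\P(N+|\K|\geq n,\ J_\infty\leq s)\leq Cs^{-\frac12}\exp\{-cn^2s^{-\delta}\}.
\end{equation}
For $|a|\leq1$ and $n\geq1$,
\begin{equation}\label{eq:ub2}
\E\big[e^{-a^2J_\infty/2};\,N+|\K|\geq n\big]\leq CS(n)^{-\frac12}e^{-cI(a,n)}.
\end{equation}
\end{Cor}

\begin{proof}
For \eqref{eq:ub1}, apply \eqref{eq:key} to each $s'=2^{-j}s\geq1$, $j\geq0$, with
$L=cn^2(s')^{-\delta}$. This is at least $1$ by \eqref{eq:V}. Then sum over $j$.

For \eqref{eq:ub2}, let $s=c'S(n)$, with $c'$ so small that \eqref{eq:ub1}
applies. If $s<1$, then $n$ is bounded and there is nothing to prove. By
\eqref{eq:captail}, the event $\{J_\infty>s\}$ contributes at most
$Cs^{-1/2}e^{-a^2s/2}$. By \eqref{eq:ub1}, the rest is at most
\[
C\sum_{s'=2^{-j}s\geq1}(s')^{-\frac12}
\exp\big\{-\tfrac14a^2s'-cn^2(s')^{-\delta}\big\}.
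\]
By the weighted inequality of means,
$a^2s'+n^2(s')^{-\delta}\geq(|a|^\delta n)^{\nu/\alpha}$. By \eqref{eq:V},
$n^2(s')^{-\delta}\geq2^{j\delta}$. The sum is thus at most
$Cs^{-1/2}\exp\{-c(|a|^\delta n)^{\nu/\alpha}\}$.
\end{proof}

\section{Compressed clusters}\label{sec:lb}

We now construct a cluster with density $b$ in a region of size $R$.

\begin{Prop}\label{P:dense}
There exist $c_*,C_*$ such that for all $b\in(0,c_*]$ and $R\geq1$ with
$bR^\beta\geq C_*w(R)$,
\[
\P\big(|\K|\geq cbR^\alpha,\ \Cp(\K)\leq CR^\nu\big)\geq cb\exp\{-Cb^2R^\nu\}.
\]
\end{Prop}

By \eqref{eq:V}, the hypothesis implies $b^2R^\nu\geq C_*^2$. We first introduce
local test functions. For $z\in G$, let $D_z=B(z,C_1R)$. Let $\Gr^{D_z}$ be the
Green operator of the walk killed outside $D_z$, and set
\[
f_z=R^{-\beta}1_{B(z,R)},\qquad\chi_z=\Gr^{D_z}f_z.
\]
By $(G_\nu)$ and $(V_\alpha)$, we can fix $C_1\geq2$ so that $\chi_z\geq c$ on
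$B(z,2R)$. Also $0\leq\chi_z\leq\Gr f_z\leq C$. We say that $D_z$ is
\emph{exhausted} when no available cable leads to a vertex of $D_z$.

\begin{Lemme}\label{L:local}
There exists $c_1$ such that, for all $z$ and $t$:

\noindent\textup{(a)} $Q_t(\chi_z)\leq CJ_t$;

\noindent\textup{(b)} if $D_z$ is exhausted at time $t$, then
$M_t(\chi_z)\leq R^{-\beta}N_t$;

\noindent\textup{(c)} if $J_t\leq c_1R^\nu$, then
$Q_t(1,\chi_z)\geq c\Cp(W_t1_{B(z,R)})$.
\end{Lemme}

\begin{proof}
(a) We have $-\Delta\chi_z=f_z-f'$, with $f'\geq0$ and $\Gr f'\leq\Gr f_z\leq C$.
Apply Lemma~\ref{L:pot}(b).

(b) Let $\bar H$ be harmonic in $D_z$ and equal to $H_t$ outside $D_z$. Then
$M_t(\chi_z)=\langle f_z,H_t-\bar H\rangle$. A zero has been found on every cable
from $A_t$ to $D_z\setminus A_t$. So $H_t1_{G\setminus A_t}$ is subharmonic in
$D_z$, and hence at most $\bar H$. Therefore $H_t-\bar H\leq\phi1_{A_t}$.

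(c) Let $W'$ and $W''$ be the restrictions of $W_t$ to $B(z,R)$ and to
$G\setminus B(z,2R)$. Outside $B(z,2R)$ we have $e_{W_t}\leq e_{W''}$. Thus
\[
e_{W_t}(B(z,2R))\geq\Cp(W'+W'')-\Cp(W'')\geq\Cp(W')(1-CR^{-\nu}J_t).
\]
The second inequality comes from taking $\mu=e_{W'}+e_{W''}$ in \eqref{eq:var}. To
conclude, recall that $Q_t(1,\chi_z)=\sum_ye_{W_t}(y)\chi_z(y)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:dense}]
We shall choose, in this order, a small $c_3\leq c_1\wedge1$, a large $\Theta$,
and finally $C_*$ and $c_*$. Let $s_j=2^j\Theta b^{-2}$, and let $j_*$ be the
largest $j$ with $s_j\leq c_3R^\nu$. For large $C_*$ we have $j_*\geq0$. Fix a
maximal $R$-separated set $\Lambda$ containing $0$.

We explore in stages $j=0,\dots,j_*$, with centres $z_j\in\Lambda$, starting from
$z_0=0$. In stage $j$ we only follow cables leading to vertices of $D_{z_j}$. The
stage \emph{succeeds} when $J_t$ reaches $s_j$, and \emph{fails} if $D_{z_j}$ is
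exhausted before that. After a failure, the exploration continues by any rule.

Suppose that stage $j$ succeeds. During this stage $W$ has changed only on
$D_{z_j}$, so subadditivity gives $\Cp(W_t1_{D_{z_j}})\geq s_j/2$. The set
$D_{z_j}$ is covered by a bounded number of balls $B(z,R)$ with $z\in\Lambda$. We
can therefore choose $z_{j+1}\in\Lambda$ with $d(z_j,z_{j+1})\leq CR$ and
$\Cp(W_t1_{B(z_{j+1},R)})\geq cs_j$. By Lemma~\ref{L:local}(c), from then on,
\begin{equation}\label{eq:centre}
Q_t(1,\chi_{z_{j+1}})\geq c_2s_j\quad\text{as long as }J_t\leq c_1R^\nu.
\end{equation}

\medskip\noindent\emph{Step 1: the first stage.}
Work under $\P$. Let $\tau$ be the end of stage $0$, and put
$\xi=M_\tau(\chi_0)$. Optional stopping, Lemma~\ref{L:local}(a) and
\eqref{eq:captail} give $\E[\xi]\geq c'$ and $\E[\xi^2]\leq C\sqrt{s_0}$. Take
$x=C'\sqrt{s_0}$, with $C'\geq1$ such that $\E[\xi^2]/x\leq c'/4$. If the stage
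fails, then $\xi\leq(R^{-\beta}N)\wedge x+\xi^2/x$ by Lemma~\ref{L:local}(b). By
\eqref{eq:ub2} with $a=0$ and \eqref{eq:V},
\[
\E\big[(R^{-\beta}N)\wedge x\big]\leq C\big(s_0/S(xR^\beta)\big)^{\frac12}.
\]
Now $xR^\beta/V(s_0)\geq bR^\beta/(\sqrt\Theta w(R))\geq C_*/\sqrt\Theta$. So the
right side is at most $c'/4$ when $C_*$ is large in terms of $\Theta$. Hence
$\E[\xi;\text{success}]\geq c'/2$, and by Cauchy--Schwarz the stage succeeds with
probability at least $cs_0^{-1/2}$.

Success means that exhausting $D_0$ produces a potential of capacity at least
$s_0$. This event is increasing in $\phi$, and so
\begin{equation}\label{eq:stage0}
\P_b(\text{stage $0$ succeeds})\geq cb/\sqrt\Theta .
\end{equation}

\medskip\noindent\emph{Step 2: fluctuations.}
Let $\mathcal M$ be a continuous $\P_b$-local martingale with $\mathcal M_0=0$ and
$\langle\mathcal M\rangle_t\leq CJ_t$. We claim that for $s\geq b^{-2}$ and
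$L\geq1$,
\begin{equation}\label{eq:fluct}
\P_b\Big(\sup_{t:J_t\leq s}|\mathcal M_t|>C\sqrt{sL}\Big)\leq Cbe^{-L}.
\end{equation}
Indeed, consider the period in which $J_t\in[2^{-i-1}s,2^{-i}s]$. By
\eqref{eq:captail}, it occurs with probability at most $Cb2^{i/2}$. Given that it
occurs, $\mathcal M$ oscillates during it by more than $C\sqrt{2^{-i}s(L+i)}$ with
probability at most $2e^{-L-i}$. Summing over $i\geq0$ gives \eqref{eq:fluct}.

Let $\mathcal B_j$ be the event that, at some time $t$ with $J_t\leq s_j$, either
$M_t>2bs_j$, or
\[
M_t(\chi_z)<bQ_t(1,\chi_z)-\tfrac14c_2bs_j
\]
for one of the possible values $z$ of $z_j$ or $z_{j+1}$. These values lie in
$\Lambda\cap B(0,C(j+1)R)$, so there are at most $C(j+1)^\alpha$ of them. Apply
\eqref{eq:fluct} with $L=cb^2s_j$ to the martingale parts of $M_t$ and
$M_t(\chi_z)$. The initial values do no harm: $M_0(\chi_z)\geq0$,
$Q_0(1,\chi_z)\leq C$, and
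$\P_b(M_0>bs_j/2)\leq Ce^{-cb^2s_j^2}\leq Cbe^{-c'b^2s_j}$. For large $\Theta$, we
obtain
\begin{equation}\label{eq:Bj}
\P_b(\mathcal B_j)\leq C(j+1)^\alpha b\,e^{-c\Theta2^j}.
\end{equation}

\medskip\noindent\emph{Step 3: the later stages.}
Suppose that stage $j\geq1$ fails at time $t$, and that $\mathcal B_j$ does not
occur. Then \eqref{eq:centre} and Lemma~\ref{L:local}(b) give
\[
N_t\geq n_j:=\tfrac14c_2bs_jR^\beta,\qquad M_t\leq2bs_j .
\]
By \eqref{eq:CM}, the density of $\P_b$ with respect to $\P_{-b}$ at this time is
$e^{2bM_t}$. So by \eqref{eq:ub2}, the $\P_b$-probability of this event is at most
\[
e^{4b^2s_j}\P_{-b}(N\geq n_j)\leq CS(n_j)^{-\frac12}
\exp\{4b^2s_j-cI(b,n_j)\}.
\]
We have $n_j/V(s_j)\geq cC_*$. By \eqref{eq:V}, the ratio $S(n_j)/s_j$ is
therefore as large as we wish when $C_*$ is large. Moreover,
\[
\frac{(b^\delta n_j)^{\nu/\alpha}}{b^2s_j}
=c\Big(\frac{R^\nu}{s_j}\Big)^{\beta/\alpha}\geq c\,c_3^{-\beta/\alpha}.
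\]
So for small $c_3$ and large $C_*$, we have $cI(b,n_j)\geq5b^2s_j$ and
$S(n_j)^{-1/2}\leq b$. The probability is then at most $Cbe^{-\Theta2^j}$.

The constants in this bound, in \eqref{eq:stage0} and in \eqref{eq:Bj} do not
depend on $\Theta$. We can thus fix $\Theta$ so that, with $\P_b$-probability at
least $cb$, all stages succeed and $\mathcal B_{j_*}$ does not occur. Let $\tau$
now be the end of stage $j_*$, and let $z=z_{j_*+1}$. By \eqref{eq:centre}, the
$\F_\tau$-measurable event
\[
E=\big\{\text{all stages succeed},\ M_\tau(\chi_z)\geq cbR^\nu,\
M_\tau\leq2bR^\nu\big\}
\]
satisfies $\P_b(E)\geq cb$. By \eqref{eq:CM}, $\P(E)\geq cbe^{-2b^2R^\nu}$.

\medskip\noindent\emph{Step 4: conclusion.}
Work under $\P$ again. On $E$, explore towards $D_z$ until it is exhausted, at a
time $\tau'$. Then $J_{\tau'}\leq J_\tau+\Cp(D_z)\leq CR^\nu$. So, given $\F_\tau$,
the increments of $M(\chi_z)$ and $M$ over $[\tau,\tau']$ are centred, with
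variance at most $CR^\nu$. Since $b^2R^\nu\geq C_*^2$, Chebyshev's inequality and
Lemma~\ref{L:local}(b) give
\[
N_{\tau'}\geq cbR^\alpha,\qquad M_{\tau'}\leq3bR^\nu
\]
with conditional probability at least $\frac12$. A Brownian motion started in
$[0,3bR^\nu]$ hits $0$ by time $R^\nu$ with probability at least
$ce^{-Cb^2R^\nu}$. Therefore
\begin{equation}\label{eq:massLB}
\P\big(N\geq cbR^\alpha,\ J_\infty\leq CR^\nu\big)\geq cb\,e^{-Cb^2R^\nu},
\end{equation}
with constants that do not depend on $c_*$ or $C_*$.

To pass from $N$ to $|\K|$, apply \eqref{eq:masscount} with
$L=C'(b^2R^\nu+\log R)$. As $b\geq R^{-\nu/2}$, for large $C'$ the exceptional
probability is at most half the right side of \eqref{eq:massLB}. Finally,
$R^\beta L/(bR^\alpha)\leq C(c_*+C_*^{-1})$. So for small $c_*$ and large $C_*$,
we get $|\K|\geq cN-CR^\beta L\geq c'bR^\alpha$.
\end{proof}

\section{Proof of main results}\label{sec:end}

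\begin{proof}[Proof of Theorem~\ref{T:joint}]
The upper bound is contained in \eqref{eq:ub1}. For the lower bound, apply
Proposition~\ref{P:dense} with $R^\nu=c's$ and $b=C'nR^{-\alpha}$. The conditions
$CV(s)\leq n\leq cs^{\alpha/\nu}$ ensure that $R\geq1$, $b\leq c_*$ and
$bR^\beta\geq C_*w(R)$. Moreover, $b^2R^\nu\asymp n^2s^{-\delta}$ and
$b\geq cs^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The upper bound follows from \eqref{eq:tilt} and \eqref{eq:ub2}. For the lower
bound, we first show that for $s\geq C$,
\begin{equation}\label{eq:typical}
\P\big(|\K|\geq cV(s),\ J_\infty\leq Cs\big)\geq cs^{-\frac12}.
\end{equation}
By \eqref{eq:captail}, $\P(s\leq J_\infty\leq Cs)\geq c's^{-1/2}$. Apply
Proposition~\ref{P:capr} with $r^\nu\asymp\eps s$ and $L=c/\eps$. Outside an event
of probability $C(\eps s)^{-1/2}e^{-c/\eps}$,
\[
J_\infty\leq\Cp_r(W_\infty)\leq CN/w(r)+s/2.
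\]
Fix $\eps$ so small that this probability is at most $c's^{-1/2}/2$. On the
remaining part of $\{s\leq J_\infty\leq Cs\}$ we have $N\geq cV(s)$. Now
\eqref{eq:masscount} with $L=\log s$ proves \eqref{eq:typical}, because
$s^{\beta/\nu}\log s=o(V(s))$.

Taking $s=CS(n)$ in \eqref{eq:typical} and using \eqref{eq:tilt}, we get
\[
\P(n\leq|\K^a|<\infty)\geq cS(n)^{-\frac12}e^{-Ca^2S(n)}.
\]
This suffices if $a=0$, or if $S(n)\leq C''(n/|a|)^{\nu/\alpha}$, since then
$a^2S(n)\leq CI(a,n)$. Otherwise let $s=C'(n/|a|)^{\nu/\alpha}$. Choosing first
$C'$ and then $C''$ large, we have $CV(s)\leq n\leq cs^{\alpha/\nu}$ and
$s\leq S(n)$. By \eqref{eq:tilt} and Theorem~\ref{T:joint},
\[
\P(n\leq|\K^a|<\infty)\geq cs^{-\frac12}
\exp\big\{-\tfrac12a^2s-Cn^2s^{-\delta}\big\}.
\]
Both terms in the exponent have order $(|a|^\delta n)^{\nu/\alpha}=I(a,n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:main}]
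Let $n_a=V(a^{-2})$. Then $S(n_a)^{-1/2}=|a|$ and $I(a,n_a)\leq1$, so
Theorem~\ref{T:main} at $n=n_a$ gives the lower bound. For the upper bound,
integrate the tail against $kn^{k-1}dn$. By \eqref{eq:V}, the range $n\leq n_a$
contributes at most $C(k)|a|n_a^k$. For $n=tn_a$ with $t\geq1$, \eqref{eq:V} gives
$n_a\geq|a|^{-\delta}$ and $I(a,n)\geq t^c$. The tail is then at most
$C|a|e^{-ct^c}$, so this range also contributes at most $C(k)|a|n_a^k$.
\end{proof}

\begin{Rk}
1) For $|a|\geq1$, the logarithm of the tail has order $-a^2n^{\nu/\alpha}$ by
\cite[Proposition~3.4]{DPR}. Together with Theorem~\ref{T:main}, this covers all
levels.

2) The constants in the exponents of our upper and lower bounds do not match, and
we do not identify the exact large deviation constant. We also leave aside the
largest cluster in a ball, the other quantity studied in \cite{DPR}.
\end{Rk}

\begin{thebibliography}{99}\small
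\bibitem{CD1} Z.~Cai and J.~Ding. One-arm exponent of critical level-set for
metric graph Gaussian free field in high dimensions. \emph{Probab. Theory Related
Fields} 191, 2025.
\bibitem{CD3} Z.~Cai and J.~Ding. Quasi-multiplicativity and regularity for metric
graph Gaussian free fields. arXiv:2412.05706.
\bibitem{CD4} Z.~Cai and J.~Ding. Scaling limit of critical loop soup clusters in
three, four, and five dimensions. arXiv:2609.08702.
\bibitem{Cat} O.~Catoni. \emph{PAC-Bayesian supervised classification}. IMS Lecture
Notes Monogr. Ser. 56, 2007.
\bibitem{Cou} T.~Coulhon. Ultracontractivity and Nash type inequalities.
\emph{J. Funct. Anal.} 141, 1996.
\bibitem{PKL} V.~de la Pe\~na, M.~Klass and T.~L. Lai. Pseudo-maximization and
self-normalized processes. \emph{Probab. Surv.} 4, 2007.
\bibitem{DW} J.~Ding and M.~Wirth. Percolation for level-sets of Gaussian free
fields on metric graphs. \emph{Ann. Probab.} 48, 2020.
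\bibitem{DPR22} A.~Drewitz, A.~Pr\'evost and P.-F. Rodriguez. Cluster capacity
functionals and isomorphism theorems for Gaussian free fields. \emph{Probab. Theory
Related Fields} 183, 2022.
\bibitem{DPR23} A.~Drewitz, A.~Pr\'evost and P.-F. Rodriguez. Critical exponents
for a percolation model on transient graphs. \emph{Invent. Math.} 232, 2023.
\bibitem{DPRarm} A.~Drewitz, A.~Pr\'evost and P.-F. Rodriguez. Arm exponent for the
Gaussian free field on metric graphs in intermediate dimensions. Preprint, 2023.
\bibitem{DPR} A.~Drewitz, A.~Pr\'evost and P.-F. Rodriguez. Cluster volumes for the
Gaussian free field on metric graphs. arXiv:2412.06772.
\bibitem{DPR26} A.~Drewitz, A.~Pr\'evost and P.-F. Rodriguez. Fractal dimension of
critical Gaussian free field sign clusters. arXiv:2610.03703.
\bibitem{Gao} Y.~Gao. Critical one-arm probabilities for metric-graph loop soups in
dimensions $d\geq3$. arXiv:2611.06298.
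\bibitem{GT} A.~Grigor'yan and A.~Telcs. Sub-Gaussian estimates of heat kernels on
infinite graphs. \emph{Duke Math. J.} 109, 2001.
\bibitem{Lup} T.~Lupu. From loop clusters and random interlacements to the free
field. \emph{Ann. Probab.} 44, 2016.
\bibitem{LW} T.~Lupu and W.~Werner. The random pseudo-metric on a graph defined via
the zero-set of the Gaussian free field on its metric graph. \emph{Probab. Theory
Related Fields} 171, 2018.
\bibitem{RSZ} P.-F. Rodriguez, J.~Shi and W.~Zhang. On the one-arm probability for
the metric graph Gaussian free field in high dimensions. arXiv:2611.05357.
\end{thebibliography}

\end{document}
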